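# Positivity of the Gross–Schoen height in large characteristic, and a uniform lower bound over number fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be a number field or a function field of one variable, and let $X/K$ be a smooth projective geometrically connected curve of genus $g\ge2$. We extend $K$ so that $X$ has semistable reduction and a class $\xi$ with $(2g-2)\xi=\omega_X$. Over number fields, all heights are divided by $[K:\mathbb Q]$. We write $w_v$ for the resulting weight of a place $v$.

Let $h(X)=\langle\Delta_\xi,\Delta_\xi\rangle$ be the height of the canonical Gross–Schoen cycle. It is the minimum of $\langle\Delta_e,\Delta_e\rangle$ over all $e$ of degree one. Zhang's main theorem [Z, Theorem 1.3.1] says that
$$h(X)=\frac{2g+1}{2g-2}\,\omega_a^2-\varphi(X),\qquad \varphi(X)=\sum_v w_v\varphi_v .\tag{1}$$
The formula does not determine the sign of $h(X)$. The standard conjectures of Grothendieck and Gillet–Soulé predict $h(X)\ge0$ [Z, Conjecture 1.4.1].

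### Previous results

To my knowledge, the best results are the following.

* The inequality $h\ge0$ holds over function fields of characteristic zero, for hyperelliptic curves, and over function fields when there is no bad reduction [Z]. There are further results in genus three [Ya, J3].
* For arbitrary curves over number fields or in characteristic $p$, the best bound is $h(X)\ge-\frac12\varphi(X)$, that is, $\omega_a^2\ge\frac{g-1}{2g+1}\varphi(X)$. It is due to Wilms [Wi], improving de Jong [J2]; see [LSW] for function fields. The quantity $\varphi(X)$ is unbounded for fixed $g$.
* Gao and Zhang [GZ1] proved $h\ge\varepsilon h_{\rm Fal}-c$ for the $\overline{\mathbb Q}$-points of a dense open subset of $M_g$, for $g\ge3$. This does not cover the complement of that subset, or characteristic $p$.

Gu [Gu] has recently extended Zhang's intersection formula for the height to other cycles, with positivity left as a conjecture.

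### New results

**Theorem A.** *For every $g\ge2$ there are an integer $N(g)\ge1$ and a real number $\kappa(g)$ with the following properties.*

1. *For every curve $X$ of genus $g$ over every function field of characteristic $p\nmid N(g)$, we have $h(X)\ge0$.*
2. *For every curve $X$ of genus $g$ over every number field, we have $h(X)\ge-\kappa(g)$.*

Thus in each genus the conjectured inequality holds in all but finitely many characteristics, and over $\overline{\mathbb Q}$ it holds up to a constant. No curves are excluded.

**Corollary.** *Over function fields of characteristic $p\nmid N(g)$, we have $\omega_a^2\ge\frac{2g-2}{2g+1}\varphi(X)$. Moreover, the semistable model $f:\mathcal X\to B$ satisfies Moriwaki's inequality*
$$(8g+4)\deg f_*\omega_{\mathcal X/B}\ \ge\ g\,\delta_0+\sum_{0<i\le g/2}4i(g-i)\,\delta_i .$$
*Over number fields, $\omega_a^2\ge\frac{2g-2}{2g+1}\bigl(\varphi(X)-\kappa(g)\bigr)$.*

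The coefficient $\frac{2g-2}{2g+1}$ is twice Wilms's, and hyperelliptic curves show that it is optimal. Moriwaki [Mo] proved his inequality in characteristic zero; see [CLV] for the obstacle in characteristic $p$.

The second theorem is explicit and holds in every characteristic. At a place $v$ of bad reduction, let $G_v$ and $\mu_v$ be the admissible Green function and measure of the reduction graph, and put $\tau_v=\int G_v(x,x)\,d\mu_v$.

**Theorem B.** *Over any number field or function field,*
$$h(X)\ \ge\ -\sum_{v\ \mathrm{bad}}w_v\,\frac{2g\tau_v-\varphi_v}{4g\tau_v-\varphi_v}\,\varphi_v-\frac12\sum_{v\mid\infty}w_v\varphi_v .$$
*Each fraction in the first sum is less than $\frac12$, and it vanishes if the graph is a tree. In particular, $h(X)\ge0$ over any function field if $\operatorname{Jac}X$ has good reduction everywhere.*

I do not obtain the full conjecture. The constants $N(g)$ and $\kappa(g)$ are not made effective, I do not show that $\kappa(g)$ can be taken to be $0$, and I do not treat the conjectured criterion for $h(X)=0$.

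### Method

On an arbitrary subvariety of $M_g$, we split the height into a Néron–Tate height and a remainder (§4). The remainder has algebraic Betti leaves (§3). This gives a section of the corresponding line bundle that is bounded at every archimedean place (§5). The non-archimedean metrics depend only on reduction graphs, so this section has norm at most $1$ in almost all residue characteristics (§6).

The use of Ax–Schanuel in §3 and of volumes in Lemma 2.2 is modelled on Gao–Zhang [GZ1, GZ2]. Theorem B refines the Hodge index argument of de Jong and Wilms.

Varieties are quasi-projective, and $\mathbb Q$-line bundles are written additively. Since $h=0$ in genus two, we assume $g\ge3$ in §§2–6.

## 2. A metrized line bundle

A *datum* on a scheme $S$ consists of:

* a smooth proper curve $X/S$ of genus $g$;
* a smooth proper curve $C/S$ of genus at least $2$, with disjoint sections $P_1,\dots,P_m$;
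* a divisor $D=\sum n_iP_i$ of degree zero and a rational number $c>0$.

In characteristic zero we also require level-3 structures on both curves. These exist after a finite étale cover. Using Deligne pairings, put
$$\mathcal G=\tfrac{2g+1}{2g-2}\langle\omega_{X/S},\omega_{X/S}\rangle,\qquad \mathcal N=-\langle D,D\rangle,\qquad L=\mathcal G-c\,\mathcal N .$$

Let $y\in S(F)$, where $F$ is $\mathbb C$ or a complete discretely valued field. The admissible metrics of Arakelov and Zhang [Z93] give norms on $\mathcal N_y$ and $\mathcal G_y$. We multiply the norm on $\mathcal G_y$ by $e^{\varphi(X_y)}$, and give $L_y$ the resulting norm.

For a point $y$ over a number field or function field, $\widehat{\deg}\,\mathcal G_y=h(X_y)$ by (1). Also $\widehat{\deg}\,\mathcal N_y$ is the Néron–Tate self-pairing of $D_y$ [Z93], which is non-negative. Hence
$$h(X_y)\ \ge\ \widehat{\deg}\,L_y .\tag{2}$$

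### Non-archimedean norms

Suppose $X_y$ and $(C_y,P_i)$ have stable models over the valuation ring of $(F,v)$. Deligne pairings on these models give a lattice $L^{\rm st}$ in $L_y$. Let $\Gamma,\Gamma'$ be the two dual graphs, where a node $xx'=f$ has length $v(f)$. By [Z93], a nonzero $\ell\in nL_y$ satisfies
$$-\log\|\ell\|=v_{L^{\rm st}}(\ell)+n\Psi,\qquad \Psi=-\tfrac{2g+1}{2g-2}\,\epsilon(\Gamma)-\varphi(\Gamma)-\tfrac c2\sum_{i,j}n_in_j\,r_{\Gamma'}(P_i,P_j).\tag{3}$$
Here $r$ is effective resistance, and $\epsilon$ is the invariant in [Z, (1.2.1)].

**Lemma 2.1.** *For fixed dual graphs, $\Psi$ is a Lipschitz function of the edge lengths $l_e$, homogeneous of degree one. Its limit when some lengths tend to zero is the function $\Psi$ of the contracted graphs.*

*Proof.* For vertices $a,b$, the derivative $\partial r(a,b)/\partial l_e$ is the square of the current through $e$ in the unit flow from $a$ to $b$. It therefore lies in $[0,1]$. So the assertions hold for resistances between vertices.

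By [Ci, §4],
$$\epsilon=\frac{4g-4}{g}\tau_{\rm BR}+\frac{\theta}{2g},\qquad \varphi=\frac{5g-2}{g}\tau_{\rm BR}+\frac{\theta}{4g}-\frac14\sum_e l_e .$$
Here $\theta=\sum_{a,b}K_\Gamma(a)K_\Gamma(b)\,r(a,b)$, with $K_\Gamma$ the canonical divisor, and $\tau_{\rm BR}=\frac14\int(\partial_x r(x,a))^2dx$ for any vertex $a$. The canonical divisor pushes forward under contraction, so only $\tau_{\rm BR}$ remains to be treated.

On an edge with ends $e^\pm$, the function $r(x,a)$ is quadratic, with second derivative $-2(l_e-r(e^+,e^-))/l_e^2$. Thus
$$\tau_{\rm BR}=\sum_e\frac{(l_e-r(e^+,e^-))^2+3\,(r(e^+,a)-r(e^-,a))^2}{12\,l_e}.$$
This is a linear combination of terms $f^2/l_e$ with $f$ Lipschitz and $|f|\le l_e$. Such a term has bounded gradient and tends to $0$ with $l_e$. ∎

### Approximation by models

Let $\mathsf M/\mathbb Q$ be the fine moduli variety of data of a fixed numerical type. By Yuan [Yu, §§2.2 and 3.3], the norms above make $L$ an adelic $\mathbb Q$-line bundle on $\mathsf M$ in the sense of [YZ2]. We use the following consequence, obtained by pull-back.

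Let $S$ be a smooth variety with a datum over a field $k\subset\mathbb C$. Fix a projective compactification and an effective Cartier divisor $E$ whose support is the boundary. For a sequence of rational numbers $\eta\to0$, there are smooth compactifications $S_\eta$ dominating it and $\mathbb Q$-line bundles $L_\eta$ on $S_\eta$ extending $L$, all defined over $k$, which converge to $L$ in the boundary topology of [YZ2]. For **every** embedding $\sigma:k\to\mathbb C$,
$$\bigl|\log(\|\cdot\|/\|\cdot\|_\eta)\bigr|\le\eta\,g_E+O_{\eta,\sigma}(1)\quad\text{on }S_\sigma(\mathbb C).\tag{4}$$
Here $\|\cdot\|_\eta$ is a continuous metric on $L_\eta$, and $g_E$ is a Green function of $E$. The same estimate holds at $\mathbb C((t))$-points, with model metrics and no error term.

In particular, let $S$ be a complex curve, $t$ a parameter at a puncture, and $\ell$ a nonzero rational section of $nL$. Letting $\eta\to0$ gives
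$$-\log\|\ell(t)\|=(\alpha+o(1))\log|t|^{-1},\tag{5}$$
where $\alpha$ is the value of (3) at the corresponding $\mathbb C((t))$-point. For $\mathcal G$, see also [JS].

**Lemma 2.2.** *Let $k\subset\mathbb C$ be algebraically closed. Suppose the curvature $c_1(L)$ is semipositive on $S(\mathbb C)$ and positive definite at one point. Then some $nL$, $n>0$, has a nonzero section over $k$ whose norm is bounded on $S_\sigma(\mathbb C)$ for each $\sigma$.*

*Proof.* We may assume $d=\dim S>0$. View $\|\cdot\|$ as a singular metric on $L_\eta+\eta E$. Its local weights are plurisubharmonic on $S(\mathbb C)$, and by (4) they are bounded above near the boundary. So its curvature current is positive.

By Boucksom [Bo, Theorem 1.2], the volume of a line bundle is at least the integral of the top power of the absolutely continuous part of such a current. Hence
$$\operatorname{vol}(L_\eta+\eta E)\ge\int_{S(\mathbb C)}c_1(L)^d>0 .$$

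By [YZ2, Theorem 5.2.1], the volumes of a sequence of models converging to an adelic line bundle converge to the volume of that bundle. Both sequences $L_\eta\pm\eta E$ converge to $L$. So $L_\eta-\eta E$ is big for small $\eta$. By (4), any nonzero section of a multiple of it has the required bounds. ∎

## 3. Algebraicity of Betti leaves

Let $S$ be a smooth connected complex variety, and let $(V,Q)$ be a polarized variation of $\mathbb Q$-Hodge structure of weight $-1$ on $S$. All our variations admit lattices. A *normal function* $\nu$ is an extension
$$0\to V\to\mathbb E\to\mathbb Q(0)\to0$$
of admissible variations of mixed Hodge structure. Let $[\nu]\in H^1(S,V)$ be the class of the underlying extension of local systems.

Each fibre of $\mathbb E_{\mathbb R}$ contains a unique lift $b$ of $1$ lying in $\mathcal F^0$. In a flat trivialization, $b$ is a real-analytic map, called the *Betti map*. Since $b$ is real, Griffiths transversality gives
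$$\operatorname{im}(db)\subset V_{\mathbb R}\cap(V^{-1,0}\oplus V^{0,-1}).\tag{6}$$

We use three standard facts about the metrized biextension $\mathbb Q$-line bundle $\mathcal B(\nu)$; see [Ha, HR] and [GZ1, §2].

**(B1)** It is the value at $(\nu,\nu)$ of a biadditive pairing, compatible with base change and with adjoints of morphisms of variations. In particular, it is additive over orthogonal direct sums.

**(B2)** Its curvature is $\beta_\nu(u,u')=2Q(db(u),db(u'))$. This is a semipositive $(1,1)$-form with kernel $\ker db$.

**(B3)** For a datum, $\mathcal N\cong\mathcal B(\nu_D)$, where $\nu_D$ is the Abel–Jacobi normal function in $H_1(C)$. Also $\mathcal G\cong\mathcal B(\nu_{\rm Ce})$, where $\nu_{\rm Ce}$ is the Ceresa normal function in $(\bigwedge^3H_1(X))(-1)/H_1(X)$.

The isomorphisms in (B3) are isometries of holomorphic $\mathbb Q$-line bundles, for fixed positive rational multiples of the natural polarizations. The statement about $\mathcal G$ is de Jong's identification [J1] of the Hain–Reed invariant with $(8g+4)$ times Zhang's $\lambda$-invariant, combined with Noether's formula.

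If $[\nu]=0$, the theorem of the fixed part shows that $\nu$ comes from a constant extension. Hence
$$[\nu]=0\ \Longrightarrow\ b\text{ is constant and }\mathcal B(\nu)\text{ is isometrically trivial}.\tag{7}$$

We say that a Hodge structure has *abelian type* if its only Hodge types are $(-1,0)$ and $(0,-1)$. Near a point where $db$ has maximal rank, the fibres of $b$ are complex submanifolds, called *leaves*.

**Proposition 3.1.** *Suppose that $V$ has connected algebraic monodromy group and no nonzero subvariation of abelian type. Let $s\in S$ be Hodge generic for $V$, with $db$ of maximal rank at $s$. Let $\Lambda$ be a small connected piece of the leaf through $s$. Then there are a smooth connected variety $U$ and a morphism $U\to S$ whose image contains $\Lambda$, such that $[\nu|_U]=0$.*

We use the mixed Ax–Schanuel theorem of Gao–Klingler and Chiu ([GK, Theorem 1.1 and the paragraph after it], [Ch]) in the following form. Let $\mathbf H$ be the connected algebraic monodromy group of an admissible variation on a smooth variety $U$. Let $\Lambda'\subset U$ be a small connected complex submanifold that is Zariski dense. Then the period map sends $\Lambda'$ into one $\mathbf H(\mathbb C)$-orbit $O$ of filtrations, and the Zariski closure of its graph in $U\times O$ has dimension at least $\dim\Lambda'+\dim O$.

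*Proof.* Resolve the singularities of the Zariski closure of $\Lambda$. Then pass to a finite étale cover $U$ on which the algebraic monodromy group $\mathbf H$ of $\mathbb E$ is connected. Some open piece of $\Lambda$ lifts to a submanifold $\Lambda'\subset U$ along which $U\to S$ is an immersion. This $\Lambda'$ is Zariski dense in $U$.

Let $W=\ker(\mathbf H\to\mathrm{GL}(V))$, viewed as a subspace of $\operatorname{Hom}(\mathbb E/V,V)=V$. By André [An], $\mathbf H$ is normal in the generic Mumford–Tate group of $\mathbb E|_U$. So $W$ is a subvariation of $V|_U$.

On $\Lambda'$ the Betti map has a constant value $b_0$. Hence the graph of the period map lies in $U\times O_0$, where
$$O_0=\{\mathcal F^\bullet\in O: b_0\in\mathcal F^0\}.$$
Consider the action map $W_{\mathbb C}\times O_0\to O$. If $\mathcal F^\bullet$ and $w\mathcal F^\bullet$ both lie in $O_0$, then $w\in\mathcal F^0\cap W_{\mathbb C}$. This space has dimension $\frac12\dim W$, because $W$ is $\mathbf H$-stable and has weight $-1$. So the fibres of the action map have dimension at most $\frac12\dim W$, and $\dim O_0\le\dim O-\frac12\dim W$. Ax–Schanuel now gives
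$$\dim U-\dim\Lambda'\ \ge\ \tfrac12\dim W.\tag{8}$$

The monodromy of $\mathbb E/W$ factors through $\mathbf H/W$, which is reductive by Deligne's semisimplicity theorem. Hence $[\nu|_U]$ maps to zero in $H^1(U,V/W)$. By (7), $db|_U$ takes values in $W_{\mathbb R}$.

At a point of $\Lambda'$, the kernel of $db|_U$ is the tangent space of $\Lambda'$. So by (8), $db|_U$ maps onto $W_{\mathbb R}$ there. By (6), $W$ has abelian type.

Finally, take the fibre of $W$ at a point of $U$ above $s$. It is a sub-Hodge structure of $V_s$ of abelian type. As $s$ is Hodge generic, the Mumford–Tate group of $V_s$ contains the monodromy group of $V$ on $S$ [An]. Thus this sub-Hodge structure extends to a subvariation on $S$. By hypothesis it is zero. So $W=0$, and $[\nu|_U]=0$. ∎

## 4. Removing the Néron–Tate part

**Proposition 4.1.** *Let $X$ be a smooth family of curves of genus $g$ over a complex variety $Z$. There are a smooth connected variety $S$, a dominant morphism $S\to Z$, and a datum on $S$ with first curve $X_S$, such that:*

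**(a)** *$L\cong\mathcal B(\nu_2)$, where $\nu_2$ is a normal function in a variation satisfying the hypotheses on $V$ in Proposition 3.1;*

**(b)** *for every $\gamma\in\operatorname{Aut}(\mathbb C)$, the bundle $L^\gamma$ of the conjugate datum has semipositive curvature on $S^\gamma(\mathbb C)$.*

*Proof.* Write $\nu=\nu_{\rm Ce}$, and let $V$ be its variation. Choose $S$ so that $X_S$ has a section and $V$ has connected algebraic monodromy group. Further dominant base changes alter neither this group nor the subvariations of $V$, and we make them freely.

**(a)** Let $V_1$ be the largest subvariation of abelian type, and put $V_2=V_1^\perp$. Let $\pi$ be the orthogonal projector onto $V_1$, and write $\nu=\nu_1+\nu_2$. If $V_1=0$, take $C=X$, $D=0$ and $c=1$. Both claims then follow from (B2) and (B3).

Otherwise $V_1=H_1(A)$ for an abelian scheme $A/S$ of relative dimension $d$, with a relatively ample class $\vartheta$ proportional to $Q$. After shrinking $S$, let $i:C\to A$ be a smooth complete intersection curve of $d-1$ divisors in a large multiple of $\vartheta$. If $d=1$, take instead a ramified double cover of $A$.

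Let $j:V_1\to H_1(C)$ be the adjoint of $i_*$. The class $i_*[C]$ is a positive multiple of $\vartheta^{d-1}$. Therefore $j$ pulls the polarization of $H_1(C)$ back to a positive rational multiple of $Q$.

A positive multiple $m_0j\nu_1$ is an admissible section of $\operatorname{Jac}(C/S)$. Such a section is algebraic, for instance by the algebraicity of mixed period maps [BBT, Theorem 1.1]. After a base change, it is $\nu_D$ for a divisor $D$ supported on disjoint sections. Put $q=m_0j\pi$, and let $q^\dagger$ be its adjoint. For some rational $c>0$ we then have
$$q\nu=\nu_D,\qquad c\,q^\dagger q=\pi .\tag{9}$$
This defines the datum. By (B1) and (B3), $c\,\mathcal N\cong\mathcal B(\nu_1)$, and so $L\cong\mathcal B(\nu_2)$.

**(b)** At a point $s$, the map $q_s$ is a Hodge class on $\operatorname{Jac}X_s\times\operatorname{Jac}C_s$. By Deligne [De], it is absolutely Hodge. That is, its transport by $\gamma$ through étale cohomology is a morphism of rational Hodge structures for the conjugate curves.

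The transported map commutes with the étale fundamental group of $S^\gamma$. By the theorem of the fixed part, it defines a morphism of variations $q^\gamma:V^\gamma\to H_1(C^\gamma)$.

The polarizations and the classes $[\nu]$, $[\nu_D]$ come from algebraic cycles, so their étale realizations are compatible with $\gamma$. Hence (9) implies that $\pi^\gamma:=c\,(q^\gamma)^\dagger q^\gamma$ is an orthogonal projector, and that $[q^\gamma\nu^\gamma]=[\nu_{D^\gamma}]$.

By (7), the Betti maps of $q^\gamma\nu^\gamma$ and $\nu_{D^\gamma}$ have the same differential. Now (B2) gives
$$c_1(L^\gamma)=\beta_{\nu^\gamma}-c\,\beta_{q^\gamma\nu^\gamma}=\beta_{(1-\pi^\gamma)\nu^\gamma}\ge0 .\qquad∎$$

## 5. A section bounded at all archimedean places

Let $Z$ be a geometrically irreducible variety over a number field $k_0\subset\mathbb C$, carrying a smooth family $X$ of genus $g$. A *bounded trivialization* over a field $k\supset k_0$ consists of:

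* a smooth geometrically connected $k$-variety $Y$ with a dominant morphism $Y\to Z_k$;
* a datum on $Y$ with first curve $X_Y$;
* a nowhere vanishing section $\ell$ of some $nL$, $n>0$, such that $\|\ell\|$ is bounded on $Y_\sigma(\mathbb C)$ for each embedding $\sigma:k\to\mathbb C$.

**Proposition 5.1.** *A bounded trivialization exists over some number field.*

*Proof.* Apply Proposition 4.1 to $Z_{\mathbb C}$. Let $k\subset\mathbb C$ be a countable algebraically closed field over which $S\to Z$ and the datum are defined. We will use that every embedding of a countable subfield of $\mathbb C$ into $\mathbb C$ extends to an automorphism of $\mathbb C$.

Choose $s\in S(\mathbb C)$ that is generic over $k$, Hodge generic for $V_2$, and of maximal Betti rank for $\nu_2$. Each condition excludes only a meagre set. Let $\Lambda$ and $U$ be as in Proposition 3.1.

**Step 1: along the leaf.** By (7) and Proposition 4.1(a), some $nL|_U$ has a holomorphic section $\ell_1$ of constant nonzero norm. By (4), it is meromorphic on a compactification of $U$, hence algebraic.

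We claim that $\|\ell_1^\gamma\|$ is constant on $U^\gamma(\mathbb C)$ for every $\gamma\in\operatorname{Aut}(\mathbb C)$. Let $B\to U$ be a morphism from a smooth connected curve. At each puncture of $B$, the number $\alpha$ in (5) is zero. By (3), $\alpha$ is defined algebraically, so it is also zero at each puncture of $B^\gamma$.

The function $-\log\|\ell_1^\gamma\|$ on $B^\gamma$ is therefore $o(\log|t|^{-1})$ at the punctures. It is subharmonic by Proposition 4.1(b). So it extends subharmonically to the compactification, and is constant. Any two points of $U^\gamma$ are joined by an irreducible curve, which proves the claim.

**Step 2: across the leaf.** Embed $S$ in a projective space over $k$. Take a linear subspace through $s$, of codimension $\dim\Lambda$ and transverse to $\Lambda$. Perturb it slightly so that it is defined over $k$. It still meets $\Lambda$ transversally at some point $s_0$.

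Let $S_1$ be the smooth locus of the $k$-Zariski closure of $s_0$ in $S$. It contains $s_0$ and lies in the perturbed subspace, so $T_{s_0}S_1\cap T_{s_0}\Lambda=0$. By (B2), $c_1(L)|_{S_1}$ is positive definite at $s_0$.

Lemma 2.2 gives a nonzero section $\ell_2$ of a multiple of $L|_{S_1}$, defined over $k$ and bounded for every $\sigma$. It does not vanish at the $k$-generic point $s_0$. Choose $u_0\in U$ above $s_0$. After taking powers and scaling $\ell_1$, both are sections of the same $nL$, and
$$\ell_1(u_0)=\ell_2(s_0).$$

**Step 3: moving the leaf.** The objects $U\to S$, $u_0$ and $\ell_1$ are defined over a finitely generated extension $k'\subset\mathbb C$ of $k$. Spread them out over a smooth $k$-variety $T$ with function field $k'$. We obtain a smooth morphism $Y\to T$ with geometrically connected fibres, a $k$-morphism $Y\to S$, and a nowhere vanishing section $\ell$ of $nL$ on $Y$. The morphism $Y\to S$ is dominant, because the image of $U$ contains the $k$-generic point $s$.

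Fix $\sigma:k\to\mathbb C$. A point of $T_\sigma(\mathbb C)$ above the generic point of $T$ is an embedding $k'\to\mathbb C$ extending $\sigma$. Extend it to $\gamma\in\operatorname{Aut}(\mathbb C)$. The fibre of $Y_\sigma$ there is $U^\gamma$, and by Step 1 we have on this fibre
$$\|\ell\|=\|\ell_2^\sigma(s_0^\gamma)\|\le\sup_{S_{1,\sigma}(\mathbb C)}\|\ell_2\|<\infty .$$
These fibres are dense in $Y_\sigma(\mathbb C)$, so the bound holds everywhere by continuity. We have a bounded trivialization over $k$.

**Step 4: specialization.** It descends to a finitely generated subfield $k_1\supset k_0$. Spread it out over a smooth $\mathbb Q$-variety $R$ with function field $k_1$. After shrinking $R$, we may assume that:

* $R$ is a $k_0$-scheme;
* the family is smooth over $R$, with geometrically connected fibres $Y_r$ that dominate $Z$;
* $R$ is finite étale over an open subset $R_0\subset\mathbb A^a_{\mathbb Q}$.

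Put $\mathfrak m(r)=\sup_{Y_r(\mathbb C)}\|\ell\|$ for $r\in R(\mathbb C)$. Smooth maps are open, so the sets $\{\mathfrak m\le j\}$, $j\in\mathbb N$, are closed. Their union contains every point above the generic point of $R$, so it is comeagre. By Baire's theorem, $\mathfrak m$ is finite on a dense open subset of $R(\mathbb C)$.

The image in $R_0(\mathbb C)$ of the complement of this subset is closed and nowhere dense. Choose $x\in R_0(\mathbb Q(i))$ such that both $x$ and $\bar x$ avoid that image. Take a closed point of $R$ above $x$. Then $\mathfrak m$ is finite at all its complex embeddings, so the fibre there is a bounded trivialization over a number field. ∎

## 6. Non-archimedean places and the proof of Theorem A

**Lemma 6.1.** *Let $\mathcal W$ be a regular scheme of finite type over $\mathbb Z$ or $\mathbb Z_p$, and let $E=\sum E_i$ be a strict normal crossings divisor. Suppose $\mathcal W\setminus E$ carries a datum whose curves extend to stable (pointed) curves over $\mathcal W$, and a trivialization $\ell$ of $nL$.*

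*For $w\in\mathcal W$ put $I(w)=\{i:w\in E_i\}$. There is a Lipschitz function $\Phi_w$ on $\mathbb R_{\ge0}^{I(w)}$, homogeneous of degree one, with the following properties.*

1. *Let $y$ be a point of $\mathcal W\setminus E$ over a complete discretely valued field, with centre $w$. Then $-\log\|\ell(y)\|=\Phi_w\bigl((v(y^*E_i))_i\bigr)$.*
2. *If $w'$ is a generization of $w$, then $\Phi_{w'}$ is the restriction of $\Phi_w$ to the face $\mathbb R_{\ge0}^{I(w')}$. In particular, only finitely many functions occur.*
3. *Fix an embedding of $\mathbb Q$ or $\mathbb Q_p$ in $\mathbb C$, and suppose $\|\ell\|$ is bounded on $(\mathcal W\setminus E)(\mathbb C)$. Then $\Phi_w\ge0$ whenever $w$ has residue characteristic zero.*

*Proof.* As a rational section of $nL^{\rm st}$, the section $\ell$ has divisor $\sum a_iE_i$. Let $t_i$ be local equations of the $E_i$ at $w$.

Over the strict henselization at $w$, each node $e$ of either fibre has a local equation $xx'=f_e$. The curves are smooth off $E$, so $f_e$ is a unit times $\prod t_i^{c_{ei}}$, with $c_{ei}\ge0$. Put $m_i=v(y^*E_i)$. The reduction graphs of $y$ are then the dual graphs at $w$, with lengths $l_e(m)=\sum_i c_{ei}m_i$. Define
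$$\Phi_w(m)=\sum_i a_im_i+n\Psi\bigl((l_e(m))_e\bigr).$$

Property 1 is (3). The graphs at $w'$ are obtained by contracting the edges with $c_{ei}=0$ for all $i\in I(w')$. So Lemma 2.1 gives property 2, as well as homogeneity and the Lipschitz bound.

For property 3, we may by property 2 replace $w$ by a complex point of the same stratum. Let the $m_i$ be positive integers. Using étale coordinates, choose a branch of an algebraic curve through this point along which $t_i$ has order $m_i$. Since $\|\ell\|$ is bounded, (5) gives $\Phi_w(m)\ge0$. Homogeneity and continuity finish the proof. ∎

**Proposition 6.2.** *Let $(Y,\ell)$ be a bounded trivialization over a number field. After replacing $Y$ by a generically finite cover of a dense open subset, it extends to a flat integral model $\mathcal Y$ of finite type over some $\mathbb Z[1/N]$, such that:*

**(a)** *$\|\ell(y)\|\le1$ for all $y\in\mathcal Y(F)$, where $F$ is any complete discretely valued field in whose residue field $N$ is invertible;*

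**(b)** *for each prime $p$, the function $\|\ell\|$ is bounded on the set of $\overline{\mathbb Q}_p$-points of the $\mathbb Q$-scheme $Y$.*

In (a), the field $F$ may have positive characteristic.

*Proof.* The moduli stacks of stable pointed curves are proper over $\mathbb Z$. So the two curves extend stably over an alteration of any projective model of $Y$ [dJ, 2.24].

**(a)** By this fact and resolution of singularities, we may assume $Y=\overline Y\setminus E$, where $\overline Y$ is smooth projective, $E$ has strict normal crossings, and the curves extend stably over $\overline Y$.

Spread this out to a smooth projective scheme $\mathcal W$ over $\mathbb Z[1/N]$. Choose $N$ so that all strata of $E$ are smooth over $\mathbb Z[1/N]$, the curves are stable over $\mathcal W$ and smooth over $\mathcal Y=\mathcal W\setminus E$, and $\ell$ trivializes $nL$ on $\mathcal Y$.

Every $w\in\mathcal W$ then has a generization of characteristic zero in its own stratum. By Lemma 6.1, $\Phi_w\ge0$. Since $\mathcal W$ is proper, every $y$ as in (a) has a centre. This proves (a).

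**(b)** Treat each component of $Y\otimes_{\mathbb Q}\mathbb Q_p$ separately. Choose a projective flat model over $\mathbb Z_p$, and alter it so that the curves extend stably. By de Jong [dJ, Theorem 6.5], there is a further alteration $\mathcal W$, regular and projective, on which the special fibre and the preimage of the boundary together form a strict normal crossings divisor $E$.

Every $\overline{\mathbb Q}_p$-point of the component lifts to a point $y$ of $\mathcal W\setminus E$. Let $w$ be its centre, and put $m=(v(y^*E_i))_i$. Let $m'$ be obtained from $m$ by setting the coordinates of the vertical components equal to zero. Each of these coordinates is at most $v(p)$.

Consider the intersection of the horizontal components through $w$ (all of $\mathcal W$ if there are none). Let $w'$ be the generic point of its component containing $w$. By the normal crossings condition, $w'$ lies on no vertical component, so it has characteristic zero. Lemma 6.1 gives $\Phi_w(m')=\Phi_{w'}(m')\ge0$.

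The finitely many functions $\Phi_w$ are Lipschitz. Hence $\Phi_w(m)\ge-c_p\,v(p)$, with $c_p$ independent of $y$. ∎

**Proof of Theorem A.** Let $\mathcal H$ be the Hilbert scheme of smooth tricanonical curves of genus $g$. It has finite type over $\mathbb Z$, and every curve of genus $g$ over a field is a fibre of its universal family.

By Noetherian induction, it suffices to prove the following for each integral closed subscheme $\mathcal Z\subset\mathcal H$: both assertions hold, with some $N$ and $\kappa$, for the points of some nonempty open subset of $\mathcal Z$. We then take the product of finitely many $N$ and the maximum of finitely many $\kappa$.

If $\mathcal Z$ lies over a prime $p$, take $N=p$.

Otherwise, apply Propositions 5.1 and 6.2 to a geometrically irreducible component of $\mathcal Z$ over a number field. After enlarging $N$, we get a dominant morphism $\mathcal Y\to\mathcal Z$ of finite type, compatible with the families of curves. By Chevalley's theorem, its image contains a nonempty open subset. A $K$-point of that subset lifts to a point $y\in\mathcal Y(K')$ for a finite extension $K'/K$. This extension changes neither the sign of $h$ nor its normalized value over number fields. By (2),
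$$h(X_y)\ \ge\ -\frac1n\sum_v w_v\log\|\ell(y)\|_v .$$

If $K$ is a function field of characteristic $p\nmid N$, every place contributes non-negatively, by Proposition 6.2(a). So $h(X_y)\ge0$.

If $K$ is a number field, the finite places prime to $N$ contribute non-negatively. At the places above $\infty$ and above the primes dividing $N$, the norm is bounded independently of $y$, by Propositions 5.1 and 6.2(b). The normalized local degrees above each place of $\mathbb Q$ sum to $1$. So $h(X_y)\ge-\kappa$, with $\kappa$ independent of $y$ and $K$. ∎

**Proof of the Corollary.** The bounds for $\omega_a^2$ follow from (1). Over a function field, Noether's formula and (1) give
$$\deg f_*\omega_{\mathcal X/B}=\frac{g-1}{6(2g+1)}\,h(X)+\sum_v w_v\lambda(X_v),$$
with $\lambda(X_v)$ as in [Z, (1.4.3)]. Cinkir [Ci] proved Zhang's conjectured inequality
$$(8g+4)\lambda(X_v)\ge g\,\delta_0(X_v)+\sum_{i>0}4i(g-i)\,\delta_i(X_v).$$
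Now apply Theorem A. ∎

## 7. Proof of Theorem B

We use the admissible adelic classes of [Z, §§2.5 and 3.5] on $X\times X$. Let $\hat\Delta$ be the admissible diagonal, and put
$$\hat\xi=\frac{\omega_a}{2g-2},\qquad x=\hat\xi^{\,2},\qquad \Xi=p_1^*\hat\xi+p_2^*\hat\xi .$$
The computations there give
$$\Xi^3=6x,\qquad \Xi^2\hat\Delta=4x,\qquad \Xi\hat\Delta^2=-(4g-4)x,\qquad \hat\Delta^3=\omega_a^2-\varphi(X).$$

Let $\mathsf f$ be the pull-back of a class of degree one on the base, and set
$$M=2\Xi-\hat\Delta,\qquad \Theta=(2g+2)\Xi-2\hat\Delta-4x\,\mathsf f .$$
The class $\Theta$ is the pull-back of the canonically metrized Néron–Tate bundle under $(P,P')\mapsto P+P'-2\xi$. So it is nef, and it is big on the generic fibre.

On the generic fibre, $M\cdot\Theta=0$ and $M^2=2-2g$. Also
$$M^2\Xi=(12-4g)x,\qquad M^2\hat\Delta=4(g+1)^2x-\varphi(X).$$
Using (1), we get
$$M^2\Theta=-8(g-1)(2g+1)x+2\varphi(X)=-4h(X)-2\varphi(X).$$
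The Hodge index theorem applied to $M$ gives Wilms's bound. We improve it by changing the metric of $M$.

At a bad place $v$ we have $\hat\Delta=\tilde\Delta+G_v$, where $\tilde\Delta$ is the closure of the diagonal in Zhang's regular model. In particular, $G_v$ is an integrable vertical class. By [Z, Lemmas 3.5.2–3.5.4], the local intersection numbers are
$$(G_v,\hat\Delta,\Xi)=(G_v,\Xi,\Xi)=0,\qquad (G_v,\hat\Delta,\hat\Delta)=-\varphi_v .$$
Therefore $(G_v,M,\Theta)=-2\varphi_v$ and $(G_v,\hat\Delta,\Theta)=2\varphi_v$.

The restriction of $\Theta$ to the diagonal has curvature $8g\mu_v$, so $(G_v,\tilde\Delta,\Theta)=8g\tau_v$. Subtracting,
$$(G_v,G_v,\Theta)=2\varphi_v-8g\tau_v .$$

The adelic Hodge index theorem ([YZ1], and [Ca] for function fields) says that $M'^2\Theta\le0$ for every integrable $M'$ with $M'\cdot\Theta=0$ on the generic fibre. Take $M'=M-\sum_v t_vG_v$ with $t_v\in\mathbb Q$. This gives
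$$4h(X)\ \ge\ -2\varphi(X)+\sum_{v\ \rm bad}w_v\bigl(4t_v\varphi_v-2t_v^2(4g\tau_v-\varphi_v)\bigr).$$

By [Z, (4.1.5)], $4g\tau_v-\varphi_v=g\tau_v+\frac14(\epsilon_v+\delta_v)>0$. The choice $t_v=\varphi_v/(4g\tau_v-\varphi_v)$ gives the stated inequality.

Each fraction is less than $\frac12$ because $\varphi_v>0$ at bad places [Ci]. For a tree, [Z, Theorem 4.3.2 and the proof of Proposition 4.4.1] give
$$\varphi_v=\sum_{i>0}\frac{2i(g-i)}g\,\delta_i(X_v)=2g\tau_v ,$$
so the fraction vanishes. ∎
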